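# The four-dimensional hierarchical self-avoiding walk at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** Brydges and Imbrie proved that, at sufficiently weak coupling, the Green's function of the four-dimensional hierarchical self-avoiding walk equals a free Green's function up to a relative error of order $1/\log|x|$, out to the correlation length. We remove the weak-coupling hypothesis: our results hold for every repulsion strength $\lambda>0$ and for the strictly self-avoiding walk. We also improve the error to $O(1/\log^2|x|)$, uniformly near the critical point in a complex sector of opening greater than $\pi$. This order is sharp, and we compute its universal coefficient. The $T^{1/2}(\log T)^{1/8}$ law for the end-to-end distance follows at all couplings.

## 1. Introduction

### 1.1 The models

Fix an integer $L\ge2$ and put $q=L^2$, $n=L^4$, $B=1-1/n$. Let $\mathcal G$ be the direct sum of countably many copies of $\mathbb Z_n$, and let $\Lambda_k$ be the sum of the first $k$ copies. Write $N(x)=\min\{k:x\in\Lambda_k\}$, $|x|=L^{N(x)}$ for $x\ne0$, and $|0|=0$. Set
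$$P_k=n^{-k}\mathbf 1_{\Lambda_k},\qquad \bar a_0=0,\qquad \bar a_k=q^{1-k}-q^{-k}\ \ (k\ge1),\qquad J=\sum_k\bar a_kP_k .$$
Then $J$ is a probability distribution, proportional to $|x|^{-6}$ for $x\neq0$. Let $X$ start at $0$ and take steps with law $J$ at rate one. This is the process of [BEI, BI1, BI2]. Its Green's function with killing rate $\mu$ is
$$G_0(\mu,x)=\sum_{j\ge0}\frac{P_j(x)-P_{j+1}(x)}{q^{-j}+\mu},\qquad G_0(0,x)=|x|^{-2}\quad(x\ne0).\tag{1.1}$$
For $|\arg\mu|\le3\pi/4$,
$$|G_0(\mu,x)|\asymp\frac{|x|^{-6}}{(|x|^{-2}+|\mu|)^2}\quad(x\neq0),\qquad |G_0(\mu,0)|\asymp\frac1{1+|\mu|}.\tag{1.2}$$
Indeed, for $x\ne0$ summation by parts turns (1.1) into $\sum_{k\ge N(x)}n^{-k}\bar a_k(q^{-k}+\mu)^{-1}(q^{1-k}+\mu)^{-1}$. In this series, and in (1.1) for $x=0$, the ratio of successive terms has modulus at most $\sqrt2/q<1/2$. So the first term dominates.

We study two models.

**(W)** For $\lambda>0$, with $\tau_y$ the time spent by $X$ at $y$ up to time $T$,
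$$c_T(x)=\mathbb E\big[e^{-\lambda\sum_y\tau_y^2}\mathbf 1_{X_T=x}\big],\qquad G(\beta,x)=\int_0^\infty e^{-\beta T}c_T(x)\,dT .$$

**(S)** For integer $T\ge1$, $c_T(x)$ is the sum of $\prod_iJ(x_{i+1}-x_i)$ over sequences of $T$ distinct points $0=x_1,\dots,x_T=x$. Here $G(\beta,x)=\sum_Te^{-\beta T}c_T(x)$.

In both models put
$$c_T=\sum_xc_T(x),\qquad\chi(\beta)=\sum_xG(\beta,x),\qquad\beta_c=\inf\{\beta\in\mathbb R:\chi(\beta)<\infty\},\qquad\varepsilon=\beta-\beta_c .$$

### 1.2 Previous results

Brydges, Evans and Imbrie [BEI] proved $|x|^{-2}$ decay of the critical Green's function of (W) for small $\lambda$. The main theorem of Brydges and Imbrie [BI2], again for small $\lambda$, says that $G$ is analytic in a sector at $\beta_c$ of opening greater than $\pi$, and that there
$$|G(\beta,x)-G_0(\beta_{\rm eff},x)|\le O(\lambda_{N(x)})\,|G_0(\beta_{\rm eff},x)|.\tag{1.3}$$
The running coupling $\lambda_{N(x)}$ is of order $1/N(x)$ up to the correlation length and stops decreasing beyond it. In [BI1] they showed that $\beta_{\rm eff}$ can be taken independent of $x$, and deduced the $T^{1/2}(\log T)^{1/8}$ law.

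On $\mathbb Z^4$, Bauerschmidt, Brydges and Slade [BBS1, BBS2] found the asymptotics of the susceptibility and of the critical two-point function. Finite-size scaling for the related hierarchical $|\varphi|^4$ model is treated in [MPS, PS].

All of these results need small coupling. As Hutchcroft notes [H, §1], the renormalisation group computations do not apply to strictly self-avoiding walk. Non-perturbative results at the upper critical dimension are known for the hierarchical Ising model [HHW] (computer-assisted) and for hierarchical percolation [H]. I know of none for (S), or for (W) with general $\lambda$.

### 1.3 New results

Let $\mathcal D=\{\varepsilon\ne0:|\arg\varepsilon|<\pi/2+\delta\}$. For (S), where $G$ is $2\pi i$-periodic, we also require $|\operatorname{Im}\varepsilon|<4$.

**Theorem 1.** *Let $L\ge2$, and consider (S), or (W) with any $\lambda>0$. Then $\beta_c$ is finite, and there are $\delta,\varepsilon_0,A,C>0$ such that the following hold.*

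*(a) $G(\beta,x)$ and $\chi(\beta)$ extend analytically to $\varepsilon\in\mathcal D$.*

*(b) For $\varepsilon\in\mathcal D$ with $|\varepsilon|\le\varepsilon_0$, and all $x$,*
$$\big|G(\beta,x)-G_0(1/\chi(\beta),x)\big|\le\frac{C}{(1+N(x))^2}\,\big|G_0(1/\chi(\beta),x)\big|,\tag{1.4}$$
$$\chi(\beta)=\frac A\varepsilon\Big(\log\frac1{|\varepsilon|}\Big)^{1/4}\Big(1+O\Big(\frac{\log\log|\varepsilon|^{-1}}{\log|\varepsilon|^{-1}}\Big)\Big).\tag{1.5}$$

*(c) For $\varepsilon\in\mathcal D$ with $|\varepsilon|\ge\varepsilon_0$, we have $|\chi(\beta)|+|G(\beta,0)|\le C/|\varepsilon|$, and for $x\ne0$,*
$$G(\beta,x)=\chi(\beta)^2J(x)+O(|\varepsilon|^{-2}|x|^{-8}).$$

*(d) As $N=N(x)\to\infty$,*
$$G(\beta_c,x)=\frac1{|x|^2}\Big(1-\frac{\kappa_L}{N^2}+O\Big(\frac{\log N}{N^3}\Big)\Big),\qquad\kappa_L=\frac{1-L^{-6}}{16(L^2-1)(1-L^{-4})^2}.$$

The constant $\kappa_L$ does not depend on $\lambda$ and is the same for (S). Letting $\varepsilon\downarrow0$, part (d) shows that the exponent $2$ in (1.4) is optimal. Both (1.4) and (d) improve on (1.3) even for small $\lambda$.

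**Theorem 2.** *In the same generality, let $T^*=\chi(\beta_c+1/T)$ and $0\le p<2$. As $T\to\infty$,*
$$c_T=e^{\beta_cT}\,\frac{T^*}T\Big(1+O\Big(\frac1{\log T}\Big)\Big),$$
$$\sum_x\Big(1+\frac{|x|}{\sqrt{T^*}}\Big)^p\Big|\frac{c_T(x)}{c_T}-\mathbb P(X_{T^*}=x)\Big|=O\Big(\frac1{\log T}\Big).$$
*In particular $c_T\sim Ae^{\beta_cT}(\log T)^{1/4}$, and for $0<p<2$,*
$$\Big(\sum_x|x|^p\,\frac{c_T(x)}{c_T}\Big)^{1/p}\sim\big(\mathbb E|X_{T^*}|^p\big)^{1/p}\asymp T^{1/2}(\log T)^{1/8}.$$

Constants may depend on $L$, $\lambda$ and $p$. For small $\lambda$, the theorem of [BI2] also allows complex $\lambda$ and an explicit wider sector, and it is uniform as $\lambda\to0$. We do not address these three points.

### 1.4 Method and credits

We follow the Mayer coefficients $b_i$ of a gas of mutually repelling walks while the jump rates are switched on one scale at a time. They satisfy an infinite system of differential equations. An inequality among $b_1,b_2,b_3$ shows that the running coupling decreases to zero from any starting value. Positivity then controls the whole system, including at complex $\beta$.

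Several ingredients come from elsewhere.

- The sign property of Mayer coefficients is classical; see [SS].
- The second virial coefficient is a standard renormalised coupling for polymers [LMS], and Lemma 4(iii) is the familiar tree bound (cf. [ACF]).
- Bounding Mayer series by a flow equation goes back to Brydges and Kennedy [BK].
- Closing a hierarchical recursion by inequalities is in the spirit of [HHW, H]. The interpolation between scales and the a priori bounds in §4 are modelled on Hutchcroft's treatment of percolation.
- The contour argument of §8 follows [BI1].

## 2. The gas of walks and its flow

A *walk* $\omega$ is a finite nonempty sequence of visits $(x_i,\sigma_i)$, each consisting of a site and a duration. In (W) put $\nu(d\sigma)=e^{-(1+\beta)\sigma-\lambda\sigma^2}d\sigma$ on $(0,\infty)$ and $\psi(\sigma,\sigma')=e^{-2\lambda\sigma\sigma'}$. In (S) let $\nu$ be a point mass of weight $e^{-\beta}$ at $1$, and put $\psi=0$.

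For $\mathbf a=(a_0,\dots,a_k)\in\mathbb C^{k+1}$ let $J_{\mathbf a}=\sum_ja_jP_j$. Define a measure on walks in $\Lambda_k$, with arbitrary starting point, by
$$\Omega(d\omega)=n^{-k}\prod_iJ_{\mathbf a}(x_{i+1}-x_i)\prod_i\nu(d\sigma_i)\prod_{i<i':\,x_i=x_{i'}}\psi(\sigma_i,\sigma_{i'}).$$
Let $G_{\mathbf a}(x)$ be the mass of the walks with displacement $x$. By symmetry it depends on $x$ only through $|x|$.

Let $1-I(\omega,\omega')$ be the product of $\psi$ over pairs of visits to a common site, one from each walk. Thus $0\le I\le1$. Write $I_{vv'}=I(\omega_v,\omega_{v'})$, and define $Z_0=1$ and
$$Z_m=\int\prod_{v<v'}(1-I_{vv'})\,d\Omega^m,\qquad F(s)=\sum_{m\ge0}Z_m\frac{s^m}{m!},\qquad\log F(s)=\sum_{i\ge1}(-1)^{i-1}b_is^i .$$
In particular $b_1=\sum_xG_{\mathbf a}(x)$. The functions $Z_m$, $b_i$, $G_{\mathbf a}(x)$ are entire in $(\beta,\mathbf a)$. In (S) the sums are finite, and in (W) a walk of duration $T$ has $\sum_y\tau_y^2\ge n^{-k}T^2$.

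**Domination.** Mayer's formula is
$$i!\,b_i=\int\phi_i\,d\Omega^i,\qquad\phi_i=(-1)^{i-1}\sum_H\prod_{vv'\in H}(-I_{vv'}),$$
summed over connected graphs $H$ on $\{1,\dots,i\}$. The function $\phi_i$ is affine in each $I_{vv'}$. When these all lie in $\{0,1\}$, it is the absolute value of the linear coefficient of the chromatic polynomial of the graph they define. Hence $\phi_i\ge0$.

Call the parameters *positive* if $\beta$ is real and all $a_j\ge0$. Positive parameters $(\beta^*,\mathbf a^*)$ *dominate* $(\beta,\mathbf a)$ if $\beta^*\le\operatorname{Re}\beta$ and $|a_j|\le a_j^*$ for all $j$. In that case
$$|b_i|\le b_i^*,\qquad|Z_m|\le Z_m^*,\qquad Z^*_{m+m'}\le Z^*_mZ^*_{m'}.\tag{2.1}$$

**The flow.** The *flow* of $\mathbf a$ consists of stages $k=0,1,\dots$. In stage $k$ the parameter vector is $(a_0,\dots,a_{k-1},t)$, with $t$ going from $0$ to $a_k$. A dot denotes $d/dt$, and $f[k]$ is the value of $f$ at the end of stage $k$. We write $\partial_j$ for the derivative in the entry with index $j$, so $\partial_k=d/dt$ in stage $k$.

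Passing from the end of one stage to the start of the next, a *merge*, produces $n$ non-interacting copies of the system. So $G_{\mathbf a}$ is unchanged and
$$F(s)\mapsto F(s/n)^n,\qquad b_i\mapsto n^{1-i}b_i.\tag{2.2}$$
Within stage $k$, differentiation in $t$ marks one step and gives it weight $n^{-k}$. Cutting the walk at that step gives $\dot Z_m=mZ_{m+1}$, that is, $\dot F=s\,\partial_s^2F$. Therefore
$$\dot b_i=-i(i+1)b_{i+1}+\sum_{i'+i''=i+1}i'i''\,b_{i'}b_{i''}.\tag{2.3}$$
The first three equations are
$$\dot b_1=b_1^2-2b_2,\qquad\dot b_2=4b_1b_2-6b_3,\qquad\dot b_3=6b_1b_3+4b_2^2-12b_4 .$$
In stage $k$ define
$$\mu=\frac1{b_1},\qquad h=\frac{2b_2}{b_1^2},\qquad g=\frac{n^kb_2}{b_1^4}.$$
We call $g$ the running coupling. Both $\mu$ and $g$ are unchanged by merges, and
$$\dot\mu=-1+h,\qquad\dot g=-n^kb_1^{-5}\,(6b_1b_3-8b_2^2).\tag{2.4}$$
For positive parameters $0\le h\le1$.

Let $S_j=\sum_{x\in\Lambda_j}G_{\mathbf a}(x)$. In stage $k\ge j$,
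$$\dot S_j=\int\big(1-I(\omega,\omega')\big)\mathbf 1\{\mathrm{end}(\omega')-\mathrm{start}(\omega)\in\Lambda_j\}\,d\Omega^2=n^{j-k}\,\partial_jb_1.\tag{2.5}$$
For the first equality, cut at the marked step and call the first piece $\omega$. For the second, cut at a marked step of weight $P_j$ and call the first piece $\omega'$. By (2.5) and translation invariance, positive parameters satisfy $0\le\partial_jb_1\le b_1^2$, that is,
$$-1\le\partial_j\mu\le0.\tag{2.6}$$

By Taylor's formula, running a stage for time $t$ acts by
$$Z_m\mapsto\sum_{l\ge0}\binom{m+l-1}{l}t^lZ_{m+l}\qquad(m\ge1).\tag{2.7}$$
We use (2.2) and (2.7) to define the flow also for sequences that do not come from walks.

**Lemma 3.** *Start the flow from any sequence with $Z_0=1$ and $|Z_m|\le z^m$. Suppose the stage lengths are complex numbers whose moduli sum to at most $\vartheta/z$, where $0\le\vartheta<1$. Then throughout the flow $|b_i|\le2\big(2z/(1-\vartheta)\big)^i$.*

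*Proof.* A merge preserves the bound $|Z_m|\le z^m$, and (2.7) preserves it with $1/z$ replaced by $1/z-|t|$. That bound gives $|F-1|\le e^{1/2}-1$, and so $|\log F|\le2$, on $|s|\le1/(2z)$. Apply Cauchy's estimate. ∎

## 3. Inequalities at arbitrary coupling

**Lemma 4.** *For positive parameters, $b_2,b_3>0$ and:*

*(i) $6b_1b_3-8b_2^2\ge b_1Q$, where $Q\ge0$, and $Q\ge4(n-1)n^{-3}\,t\,b_2[k-1]^2$ in stage $k\ge1$;*

*(ii) $b_3^2\le\frac32b_2b_4$;*

*(iii) $g\le C(\partial_\beta\mu)^2$.*

*Proof.* (i) Put $Q=\int I_{12}I_{13}(1-I_{23})\,d\Omega^3$. Mayer's formula gives
$$2b_2=\int I_{12}>0,\qquad6b_3=2\int I_{12}I_{13}+Q.$$
By Cauchy–Schwarz, $b_1\int I_{12}I_{13}\ge(2b_2)^2$. This proves the first inequality, and also $b_3>0$.

To bound $Q$, choose an ordered pair of distinct cosets of $\Lambda_{k-1}$ in $\Lambda_k$. Let $\omega_1$ consist of a walk in the first coset, one step of weight $tn^{-k}$, and a walk in the second. Let $\omega_2$ lie in the first coset and $\omega_3$ in the second, so that $I_{23}=0$. On each coset, $\Omega$ is at least $1/n$ times the measure at the end of stage $k-1$. Hence $Q\ge n(n-1)\,t\,(2n^{-2}b_2[k-1])^2$.

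(ii) Put $w_v=\frac32(I_{1v}+I_{2v})-I_{1v}I_{2v}$, so that $\int I_{12}w_3=6b_3$. Cauchy–Schwarz for the measure $I_{12}\,d\Omega^2$ gives
$$(6b_3)^2\le2b_2\int I_{12}w_3w_4\,d\Omega^4=\frac{b_2}3\int\Psi\,d\Omega^4 .$$
Here $\Psi$ is the sum of $I_{12}w_3w_4$ over the six choices of the pair that plays the role of $\{1,2\}$.

We claim $\Psi\le\frac{27}4\phi_4$. Both sides are affine in each $I_{vv'}$, so it suffices to check graphs on four vertices. Both vanish on disconnected graphs. The connected graphs give:

| | path | star | triangle with pendant edge | 4-cycle | $K_4$ minus an edge | $K_4$ |
|---|---|---|---|---|---|---|
| $\Psi$ | $9/4$ | $27/4$ | $33/4$ | $9$ | $16$ | $24$ |
| $\phi_4$ | $1$ | $1$ | $2$ | $3$ | $4$ | $6$ |

Since $\int\phi_4=24b_4$, we obtain $36b_3^2\le54b_2b_4$.

(iii) We have $I(\omega,\omega')\le C\sum_y\tau_y(\omega)\tau_y(\omega')$, with $C=2\lambda$ in (W) and $C=1$ in (S). By translation invariance, $\int\tau_y\,d\Omega=-n^{-k}\partial_\beta b_1$. Thus $2b_2\le Cn^{-k}(\partial_\beta b_1)^2$. ∎

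Call positive parameters $(\beta,a_0,\dots,a_K)$ *$M$-regular* if $a_k\ge\bar a_k$ for $k<K$, and $M^{-1}q^k\le b_1\le Mq^k$ throughout stage $k$ for each $k\le K$.

**Proposition 5.** *There is a constant $C_M$ such that, for $M$-regular parameters, in every stage $k\le K$,*
$$b_i\le q^{ik}\Big(\frac{C_M}{k+1}\Big)^{i-1}\qquad\text{for all }i\ge2 .$$

*Proof.* By (2.4) and Lemma 4(i), $g$ is nonincreasing. Since $b_2[k-1]\asymp q^{2k}g[k-1]$, for $1\le k<K$ we have
$$g[k-1]-g[k]\ge\int_0^{\bar a_k}n^kb_1^{-4}Q\,dt\ge c\,g[k-1]^2 .$$
So $1/g[k]\ge1/g[k-1]+c$. Also $g\le M^2$, because $h\le1$. Hence $g$ and $h$ are at most $C/(k+1)$ in stage $k$. This is the case $i=2$.

Choose $k_0=k_0(M)$ so that $\Theta:=\log b_1\ge12$ and $h\le1/20$ in stages $k\ge k_0$. For $k\le k_0$ the proposition follows from $Z_m\le b_1^m$ and Lemma 3 with $\vartheta=0$.

For $k\ge k_0$ put $V_i=i\,n^{(i-1)k}b_i/b_1^{2i}$, which is unchanged by merges. Dropping the negative term in (2.3) gives
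$$\dot V_i\le2ihb_1V_i+ib_1^2\sum_{\substack{i'+i''=i+1\\ i',i''\ge2}}V_{i'}V_{i''}.\tag{3.1}$$
We compare with
$$\bar V_i=\frac{A_1}{i^2\Theta}\Big(\frac{Db_1}\Theta\Big)^{i-2}.$$
Choose $A_1$ so that $V_2=2g\le\bar V_2$. At the start of stage $k_0$ we have $V_i\le C^i$. So we can choose $D\ge70A_1$ with $V_i\le\bar V_i$ at that time for all $i\ge3$.

For $i\ge3$,
$$\frac{d\bar V_i}{dt}=b_1(1-h)\Big(i-2-\frac{i-1}\Theta\Big)\bar V_i\ge\frac i5\,b_1\bar V_i .$$
Since $\sum_{i'+i''=i+1}(i'i'')^{-2}\le7i^{-2}$, the right side of (3.1) evaluated at $\bar V$ is at most $ib_1\bar V_i(\frac1{10}+7A_1/D)\le\frac i5b_1\bar V_i$. Induction on $i$ and Gronwall's inequality give $V_i\le\bar V_i$. Finally use $\Theta\asymp k+1$ and $b_1\le Mq^k$. ∎

## 4. The critical flow

From now on "the flow" means the flow of $(\bar a_k)$, unless stated otherwise. In stage $k\ge1$ put
$$r=q^{1-k}-t,\qquad\ell=1+\log(1/r),\qquad u=n^{-k}r^{-2}.$$
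Stage $0$ has length zero, and we give it $r=1$. Thus $r$ is the time remaining, and $\ell\asymp k+1$. Also $1/n\le u\le1$, and $\int u\,d\ell=B/2$ over each stage $k\ge1$. A prime on a flow quantity denotes $d/d\ell=r\,d/dt$.

For real $\beta$, monotone convergence gives $b_1\uparrow\chi(\beta)$ and $G_{\mathbf a}(x)\uparrow G(\beta,x)$ along the flow.

**Proposition 6.** *The critical point $\beta_c$ is finite. At $\beta_c$, with $R=b_1b_3/b_2^2$,*
$$1\le rb_1\le1+C/\ell,\qquad R=4+O(1/\ell),\qquad g\asymp1/\ell,\qquad g'=-16ug^2+O(\ell^{-3}).$$
*Moreover $1/g[k]=8Bk+O(\log k)$ as $k\to\infty$.*

*Proof.* By (2.4), $\mu-r$ increases to $1/\chi$. So $\chi<\infty$ if and only if $\mu>r$ at some time. This is an open condition on $\beta$. It holds for large $\beta$, since $b_1[0]=\int d\nu\to0$.

Counting walks with at most one step between cosets of $\Lambda_{k-1}$ gives
$$b_1[k]\ge b_1[k-1]+B\bar a_k\,b_1[k-1]^2 .$$
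So once $q^{-k}b_1[k]\ge q/B$, this sequence is nondecreasing and $\chi=\infty$. This happens at $k=0$ when $\beta$ is very negative. Hence $\beta_c$ is finite and $\chi(\beta_c)=\infty$.

It follows that at $\beta_c$ we have $\mu\le r$. Continuity from $\beta>\beta_c$ gives $q^{-k}b_1[k]\le q/B$. The critical flow is therefore $M$-regular up to every time, with a fixed $M$. By Proposition 5, $r-\mu=\int_0^rh\,dr=O(r/\ell)$, which gives the first claim.

We use twice the elementary fact that if $f'\le-cf+C/\ell$ for large $\ell$, then $f\le C'/\ell$. Both $R$ and $Y=gR=n^kb_3/(b_2b_1^3)$ are unchanged by merges. By (2.3),
$$\dot Y=b_1\big(4g-(1-3h)Y\big)+Y\Big(\frac{6b_3}{b_2}-\frac{12b_4}{b_3}\Big).$$
The last term is nonpositive by Lemma 4(ii). So $Y=O(1/\ell)$, and hence $b_3/(b_1b_2)=O(1/\ell)$. Next, (2.3) gives
$$R'=rb_1\Big[4-\Big(1+h-\frac{12b_3}{b_1b_2}\Big)R-\frac{12b_4}{b_2^2}\Big],\qquad(1/g)'=(6R-8)\,u\,(rb_1)^3.$$
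Since $b_4\ge0$, the first equation shows that $R$ is bounded. The second then gives $g\ge c/\ell$. With Proposition 5 this yields $b_4/b_2^2=O(1/\ell)$. Therefore $R'=4-R+O(1/\ell)$, and $R=4+O(1/\ell)$. Finally $(1/g)'=16u+O(1/\ell)$, which we integrate. ∎

## 5. The complex critical window

A subscript $c$ denotes the value at $\beta_c$. Put $\rho_\ell=\eta\,r\,\ell^{1/4}$, and note that $(\log\rho_\ell)'\le-3/4$.

**Proposition 7.** *There are $\eta,A_0>0$ such that, for all $\ell\ge1$ and all complex $|\varepsilon|\le\rho_\ell$,*
$$|\mu-\mu_c|\le\tfrac12\mu_c,\qquad\mu=\mu_c+\varepsilon\,g_c^{1/4}\big(A_0+O(1/\ell)\big).$$

*Proof.* Call $\ell$ *good* if $b_1\neq0$ and the first inequality holds on the disc $|\varepsilon|\le\rho_\ell$. Given $\ell_0$, all $\ell\le\ell_0$ are good when $\eta$ is small. Suppose that all $\ell\le\ell_1$ are good, where $\ell_1\ge\ell_0$. Until $\eta$ is fixed, the constants below do not depend on $\eta,\ell_0,\ell_1$.

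For $\ell\le\ell_1$, the flow at $\beta_c-\rho_\ell$ is regular up to time $\ell$. By (2.1), (2.4) and Proposition 5, $|g|\le C$ and $|g'|\le C\ell^{-2}$ on $|\varepsilon|\le\rho_\ell$. Apply the maximum principle to $(g'-g_c')/\varepsilon$, and to $(g-g_c)/\varepsilon$ at $\ell=1$. Integration in $\ell$ gives
$$|(g-g_c)/\varepsilon|\le C\ell^{-2}/\rho_\ell\qquad(|\varepsilon|\le\rho_\ell).$$
The maximum principle also gives $\mu/\mu_c=1+O(|\varepsilon|/\rho_\ell)$.

By (2.4), the analytic function $\Delta=(\mu-\mu_c)/\varepsilon$ satisfies
$$\Delta'=2rn^{-k}\Big[\frac{g-g_c}{\varepsilon\mu^2}-g_c\,\frac{\mu+\mu_c}{\mu^2\mu_c^2}\,\Delta\Big].$$
The coefficient of $\Delta$ is $-4ug_c\big(1+O(1/\ell+|\varepsilon|/\rho_\ell)\big)$. By Proposition 6 the leading term cancels in the equation for $H=g_c^{-1/4}\Delta$, leaving
$$H'=O\Big(\frac1{\ell^2}+\frac{|\varepsilon|}{\ell\rho_\ell}\Big)H+O\Big(\frac1{\eta\ell^2}\Big).\tag{5.1}$$

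The integral of $|\varepsilon|/\rho_\ell$ over the times with $|\varepsilon|\le\rho_\ell$ is at most $4/3$. Also $|H(\ell_0)|\le C(\ell_0)$, uniformly for small $\eta$. So Gronwall's inequality gives, for $\ell_0\le\ell\le\ell_1$,
$$|\mu-\mu_c|/\mu_c\le C\eta|H|\le C\big(\eta\,C(\ell_0)+1/\ell_0\big).$$
Choose $\ell_0$ large and then $\eta$ small, so that this is at most $1/4$. By continuity all times are good, and $H$ is bounded.

At $\varepsilon=0$, (5.1) gives $H=A_0+O(1/\ell)$ for some $A_0$. Here $\Delta=\partial_\beta\mu\ge0$, so Lemma 4(iii) gives $H\ge c\,\ell^{-1/4}$. This forces $A_0>0$.

For $|\varepsilon|\le\rho_\ell$ and $\ell\ge2$, the Schwarz lemma gives
$$|H(\ell/2,\varepsilon)-H(\ell/2,0)|\le C\rho_\ell/\rho_{\ell/2}=O(1/\ell).$$
By (5.1), $H$ changes by $O(1/\ell)$ between $\ell/2$ and $\ell$. ∎

**Lemma 8.** *There are $\eta_1,M>0$ with the following property. Take a time $\ell$ in stage $k$, an index $j\le k$, and $|\varepsilon|\le\rho_\ell$. Add a complex number $\alpha$ with $|\alpha|\le\eta_1q^{-k}$ to entry $j$ of the parameter vector. Then*
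$$|b_1|\le Mq^k,\qquad|b_i|\le q^{ik}\big(M/(k+1)\big)^{i-1}\quad(i\ge2).$$
*Consequently, at $\alpha=0$, $|\partial_jb_i|\le C_i\,q^{(i+1)k}(k+1)^{1-i}$ for $i\ge1$.*

*Proof.* Dominate by taking $\beta^*=\beta_c-\rho_\ell$ and adding $|\alpha|$ in place of $\alpha$. By (2.6) the addition lowers $\mu$ by at most $|\alpha|$. So by Proposition 7 the dominating parameters are regular, with a fixed constant, if $\eta_1$ is small. Apply Proposition 5 and (2.1), and then Cauchy's estimate in $\alpha$. ∎

## 6. Beyond the window

When $\operatorname{Re}\varepsilon<0$, the dominating flow eventually diverges. The next lemma lets us pass to Lemma 3 before this happens. At the end of stage $K$ write $\tilde b_i=q^{-iK}b_i$ and $\tilde Z_m=q^{-mK}Z_m$.

**Lemma 9.** *Given $M\ge1$ and $\theta\in(0,1)$, there are $\delta_1>0$, $\vartheta\in(\theta,1)$, $K_0$ and $C$ with the following property. Suppose that $K\ge K_0$, that starred parameters dominate unstarred ones, and that*
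$$|\tilde b_1|\le\theta,\qquad\tilde b_1^*\le1+\delta_1,\qquad\tilde b_2^*\ge\frac1{MK},\qquad\tilde b_i^*\le\Big(\frac MK\Big)^{i-1}\quad(i\ge2).$$
*Then for all $m\ge1$,*
$$\tilde Z_m=\tilde b_1^{\,m}-m(m-1)\tilde b_2\tilde b_1^{\,m-2}+\mathcal R_m,\qquad|\mathcal R_m|\le CK^{-2}\vartheta^m .$$

*Proof.* Write $F(q^{-K}s)=e^{\tilde b_1s+U(s)}$. For $|s|\le K/(2M)$,
$$|U|\le2M|s|^2/K,\qquad|U+\tilde b_2s^2|\le2M^2|s|^3/K^2,$$
and the same holds with stars. Fix $\xi>0$ such that $\xi\le\theta/(2M)$, $4M^3\xi\le1$ and $\theta_1:=\theta e^{2M\xi/\theta^2}<1$.

The number $\mathcal R_m/m!$ is the coefficient of $s^m$ in $e^{\tilde b_1s}(e^U-1+\tilde b_2s^2)$. For $m\le\xi K$, use Cauchy's estimate on $|s|=m/\theta$ together with $m!\le e\sqrt m\,(m/e)^m$. This gives $|\mathcal R_m|\le CK^{-2}m^5\theta_1^m$.

For $\xi K/4\le m\le\xi K$, positivity gives
$$\tilde Z_m^*\le m!\,m^{-m}F^*(q^{-K}m)\le e\sqrt m\,\exp\Big(\delta_1m-\frac{m^2}{2MK}\Big)\le e^{-\xi m/(16M)},$$
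provided $\delta_1=\xi/(32M)$ and $K$ is large. Every $m>\xi K$ is a sum of integers from this range. So by (2.1), $|\tilde Z_m|\le e^{-\xi m/(16M)}$ for all $m>\xi K$.

For such $m$, then, $\mathcal R_m$ is exponentially small in $m$. The factor $K^{-2}$ is supplied by $1\le(m/\xi K)^2$. Choose $\vartheta$ close enough to $1$ to absorb the powers of $m$. ∎

For small $\varepsilon\ne0$, let $K=K(\varepsilon)$ be the last stage at whose end $|\varepsilon|\le\rho_\ell$. Thus $|\varepsilon|\asymp q^{-K}K^{1/4}$. Write $\hat k=\min(k,K)$.

**Proposition 10.** *If $\delta$ and $\varepsilon_0$ are small, then for $\varepsilon\in\mathcal D$ with $|\varepsilon|\le\varepsilon_0$, in every stage $k\ge1$, for $j\le k$ and $i\le3$,*
$$|b_1|\asymp q^{\hat k},\qquad|b_i|\le Cq^{i\hat k}\,\hat k^{1-i},\qquad|\partial_jb_i|\le Cq^{(i+1)\hat k}\,\hat k^{1-i}.\tag{6.1}$$
*Moreover*
$$\lim_{r\to0}\mu=A_0\,\varepsilon\,g_c[K]^{1/4}\big(1+O(1/K)\big).\tag{6.2}$$

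*Proof.* For $k\le K$, (6.1) follows from Proposition 7 and Lemma 8.

*Step 1: Lemma 9 applies at the end of stage $K$.* Put $w=A_0q^K\varepsilon\,g_c[K]^{1/4}$. Then $|w|\asymp1$, $\arg w=\arg\varepsilon$, and
$$q^K\mu[K]=1+w+O(1/K).$$
We have $|1+w|^2\ge1+|w|^2-2\delta|w|$. So $|\tilde b_1|$ is at most a constant less than $1$, uniformly for small $\delta$ and $\varepsilon_0$. Dominate with $\beta^*=\beta_c-\delta|\varepsilon|$. By Proposition 7, $\tilde b_1^*\le1+C\delta+C/K$.

Now add $\alpha$ to one entry $j$, where $|\alpha|\le\eta_2q^{-K}$ and $\eta_2\le\eta_1$. Add $|\alpha|$ to the same entry of the starred vector. If $j>K$, nothing changes up to stage $K$. If $j\le K$, then $\tilde b_1$ and $\tilde b_1^*$ change by $O(\eta_2)$, by Lemma 8 and the Schwarz lemma.

Lemma 8 gives the required upper bounds on $\tilde b_i^*$. By (2.1), $\tilde b_2^*$ is at least its critical value, which is at least $c/K$. Thus $M$ and $\theta$ in Lemma 9 can be fixed first, and its hypotheses then hold for all small $\delta,\varepsilon_0,\eta_2$.

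*Step 2: the later stages.* Restart the flow at the end of stage $K$ from the sequence
$$Z_m^\zeta=q^{mK}\big(\tilde b_1^{\,m}-\zeta\,m(m-1)\tilde b_2\tilde b_1^{\,m-2}+\zeta^2\mathcal R_m\big),\qquad Z_0^\zeta=1 .$$
The true flow is the case $\zeta=1$. By Lemma 9 there are $c>0$ and $\vartheta_1<1$ such that $|Z^\zeta_m|\le(\vartheta_1q^K)^m$ for $|\zeta|\le cK$.

The remaining stage lengths have total modulus at most $(1+\eta_2)q^{-K}$. Decrease $\eta_2$ so that $\vartheta_1(1+\eta_2)<1$. By Lemma 3, at all later times $b_i^\zeta$ is analytic in $(\zeta,\alpha)$ and is $O(q^{iK})$ for $i\le3$.

Initially $F^\zeta=e^{zs}(1+\zeta\pi(s))+O(\zeta^2)$, for a number $z$ and a polynomial $\pi$ of degree at most two. Merges preserve this form. So does the linear map (2.7): it sends $e^{zs}$ to $e^{zs/(1-tz)}$, and we may differentiate this identity twice in $z$.

Hence $b_2^\zeta$ vanishes at $\zeta=0$, and $b_3^\zeta$ vanishes there to second order. The Schwarz lemma gives $|b_i|\le Cq^{iK}K^{1-i}$ at $\zeta=1$ for $i\le3$. Cauchy's estimate in $\alpha$ bounds $\partial_jb_i$.

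Finally take $\alpha=0$. We have $\dot\mu=-1+2b_2\mu^2$ with $|b_2|\le Cq^{2K}/K$, and $|\mu[K]|\le\frac32q^{-K}$. For large $K$ a continuity argument gives
$$\mu=r+q^{-K}\big(w+O(1/K)\big)$$
at all later times. This proves $|b_1|\ge cq^K$ and (6.2). ∎

**Proposition 11.** *For every $\varepsilon_0>0$ there are $\delta,C>0$ such that, for $\varepsilon\in\mathcal D$ with $|\varepsilon|\ge\varepsilon_0$, in every stage $k$, for $j\le k$ and $i\le3$,*
$$|b_i|\le C|\varepsilon|^{-i},\qquad|\partial_jb_i|\le C|\varepsilon|^{-i-1}.$$

*Proof.* Take $\delta\le\pi/16$, and first let $|\varepsilon|$ be large. In (W),
$$Z_m[0]=\int_0^\infty\frac{\sigma^{m-1}}{(m-1)!}\,e^{-(1+\beta)\sigma-\lambda\sigma^2}d\sigma .$$
Rotate the ray of integration by $\pi/8$, in the direction opposite to $\arg\varepsilon$. This gives $|Z_m[0]|\le(C/|\varepsilon|)^m$. The same bound holds in (S), where $Z_1[0]=e^{-\beta}$ and $Z_m[0]=0$ for $m\ge2$. Apply Lemma 3 with one entry perturbed by $|\alpha|\le c|\varepsilon|$, and then Cauchy's estimate.

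By compactness it now suffices to prove the bounds near each $\varepsilon_1\ne0$ with $\operatorname{Re}\varepsilon_1\ge0$, where in (S) also $|\operatorname{Im}\varepsilon_1|\le4$. We claim that at $\varepsilon_1$,
$$\limsup_{K\to\infty}q^{-K}|b_1[K]|<1.\tag{6.3}$$
If $\operatorname{Re}\varepsilon_1>0$, then $b_1$ is bounded and this is clear.

If $\varepsilon_1=iy$, choose $\sigma\in(0,1]$ with $e^{iy\sigma}\ne1$, taking $\sigma=1$ in (S). Let $f$ be the density (in (S), the mass function) of the total duration under $\Omega/b_1$, at $\beta_c$ and at the end of stage $K$. Deleting the last $\sigma$ units of a walk shows that $f(T+\sigma)\le C_1f(T)$ for $T>0$, with $C_1=e^{|\beta_c|}$.

Put $f_1=f\mathbf 1_{T>\sigma}$. Its mass tends to $1$, because $b_1[K]\to\infty$ at $\beta_c$. Since $f\ge(f_1+f_1(\cdot+\sigma))/(2C_1)$, the Fourier transform satisfies
$$|\hat f(y)|\le1-\frac{\|f_1\|_1}{2C_1}\big(2-|1+e^{iy\sigma}|\big).$$
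Also $q^{-K}b_1[K]\to1$ at $\beta_c$. This proves (6.3).

Choose $\theta<1$ above the limit superior in (6.3), and fix a large $K$. By Lemma 8 and continuity, Lemma 9 applies for all $\varepsilon$ near $\varepsilon_1$ and all small perturbations $\alpha$ of one entry, with $\beta^*$ slightly below $\beta_c$. It gives $|Z_m[K]|\le(\vartheta_1q^K)^m$ with $\vartheta_1<1$. Lemma 3 and Cauchy's estimate bound the flow after stage $K$. The finitely many earlier stages are bounded by continuity. ∎

## 7. Proof of Theorem 1

### Analyticity, part (c) and the susceptibility

Let $x\ne0$ and $N=N(x)$. Then $G_{\mathbf a}(x)=(S_N-S_{N-1})/(Bn^N)$, and this vanishes until stage $N$ begins. By (2.5),
$$\dot G_{\mathbf a}(x)=n^{-k}\,\frac{n\,\partial_Nb_1-\partial_{N-1}b_1}{n-1}\quad(k\ge N),\qquad\dot G_{\mathbf a}(0)=n^{-k}\partial_0b_1.\tag{7.1}$$
By Propositions 10 and 11, $\sum_x|\dot G_{\mathbf a}(x)|$ is bounded along the flow, locally uniformly in $\mathcal D$. The total time is $1$, so $G_{\mathbf a}$ converges in $\ell^1(\mathcal G)$, locally uniformly. The limit is analytic and equals $G$ for $\operatorname{Re}\varepsilon>0$. This proves (a), and shows that $b_1\to\chi$.

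Since $K=\log_q|\varepsilon|^{-1}+O(\log\log|\varepsilon|^{-1})$, formula (6.2) and Proposition 6 give (1.5).

Now let $|\varepsilon|\ge\varepsilon_0$. The bounds on $\chi$ and $G(\beta,0)$ follow from Proposition 11 and (7.1). Since $\dot b_2=O(|\varepsilon|^{-3})$ and merges divide $b_2$ by $q^2$, we have $b_2=O(|\varepsilon|^{-2}q^{-k})$ in stage $k$.

In stage $j$, $\partial_jb_1=b_1^2-2b_2$. From then on $\partial_jb_1$ and $b_1^2$ are unchanged by merges and have time derivatives $O(|\varepsilon|^{-3})$. So $\partial_jb_1=\chi^2+O(|\varepsilon|^{-2}q^{-j})$ in all stages $k\ge j$. Integrating (7.1), and using $J(x)=\sum_{k\ge N}\bar a_kn^{-k}$, proves (c).

### The estimate (1.4)

Let $\varepsilon$ be as in Proposition 10. We also allow $\varepsilon=0$, with $K=\infty$ and $1/\chi=0$. In that case (6.1) holds for $i\le4$, by Lemma 8.

By (6.1) and (7.1), $|G(\beta,x)|\le Cq^{-N(x)}$. With (1.2), this proves (1.4) for bounded $N(x)$.

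Because $G$ is radial, $G*(P_j-P_{j+1})$ is a multiple of $P_j-P_{j+1}$. Evaluating at $0$ and telescoping gives
$$G=\sum_{j\ge0}\Gamma_j\,(P_j-P_{j+1}),\tag{7.2}$$
where $\Gamma_j$ is the limit along the flow of $\Gamma=(S_j-S_{j+1}/n)/B$. We shall prove that for large $j$,
$$1/\Gamma_j=q^{-j}+1/\chi+\Pi_j,\qquad|\Pi_j|\le Cj^{-2}q^{-j}.\tag{7.3}$$

*The equations.* Fix $j\ge1$. In stages $k>j$ define
$$d_i=B^{-1}n^{j-k}(\partial_{j+1}-\partial_j)b_i .$$
A merge multiplies $d_i$ by $n^{-i}$. By (2.5) and (2.3),
$$\begin{aligned}\dot\Gamma&=-d_1,&\dot d_1&=2b_1d_1-2d_2,\\ \dot d_2&=4b_1d_2+4b_2d_1-6d_3,\qquad&\dot d_3&=6b_1d_3+6b_3d_1+8b_2d_2-12d_4.\end{aligned}\tag{7.4}$$
At the start of stage $j+1$, $\partial_{j+1}b_i$ is the right side of (2.3). By (2.2), $\partial_jb_i$ is the same expression with $b_{i+1}$ replaced by $nb_{i+1}$. The initial values are therefore
$$\Gamma=b_1,\qquad d_i=i(i+1)b_{i+1}.\tag{7.5}$$

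*A propagation rule.* Put $\gamma=1/\hat j$ and $E_i=n^{j-k}q^{(i+1)\hat k}$. Write $\lesssim$ or $\tilde O$ for bounds in stage $k$ that hold up to a factor $C(k-j)^C$.

We have $b_1=\dot b_1/b_1+hb_1$. By (6.1), the integral of $|hb_1|$ over stage $l$ is at most $Cq^{\hat l-l}/\hat l\le C/l$. So, from a time in stage $l>j$ to a later time in stage $k$,
$$n^{-i(k-l)}\Big|\exp\int2ib_1\,dt\Big|\lesssim n^{-i(k-l)}q^{2i(\hat k-\hat l)}\le\min\Big\{1,\frac{E_i[k]}{E_i[l]}\Big\}.\tag{7.6}$$
Also, the integral of $E_{i+1}$ over a stage is at most $CE_i$. Variation of constants now gives the following rule:

> If $|d_i|\le C\gamma^iE_i$ initially, and $|\dot d_i-2ib_1d_i|\lesssim\gamma^iE_{i+1}$, then $|d_i|\lesssim\gamma^iE_i$.

By (6.1) we already know $|d_i|\le C\gamma^{i-1}E_i$. Applying the rule successively to (7.4) and (7.5) gains one power of $\gamma$:
$$|d_1|\lesssim\gamma E_1,\qquad|d_2|\lesssim\gamma^2E_2,\qquad\text{and, if }\varepsilon=0,\quad|d_3|\lesssim\gamma^3E_3.\tag{7.7}$$
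Since $E_1\le q^{2\hat j}$, we get $\Gamma=b_1[j](1+O(\gamma))$. Thus $|\Gamma|\asymp q^{\hat j}$ when $j$ is large and $\varepsilon_0$ is small.

*The cancellation.* Define
$$\Pi=\frac1\Gamma-\mu-(q^{-j}-r),\qquad\Phi=\dot\Pi=\frac{d_1}{\Gamma^2}-\frac{2b_2}{b_1^2}.$$
Both vanish initially, by (7.5). A merge leaves $\Pi$ unchanged and divides $\Phi$ by $n$. By (7.4) and (2.3),
$$\dot\Phi=2b_1\Phi+\Sigma,\qquad\Sigma=-\frac{2d_2}{\Gamma^2}+\frac{2d_1^2}{\Gamma^3}+\frac{12b_3}{b_1^2}-\frac{8b_2^2}{b_1^3}.\tag{7.8}$$
By (6.1) and (7.7), $|\Sigma|\lesssim\gamma^2q^{\hat k}$. Then (7.6) gives $|\Phi|\lesssim\gamma^2q^{\hat j-j}\le j^{-2}$. Integration over the stages $k>j$, whose lengths are $O(q^{-k})$, proves (7.3).

By (6.2), $|\arg(1/\chi)|\le2\pi/3$ for small $\delta$ and $\varepsilon_0$. So for large $j$, (7.3) gives
$$\Big|\Gamma_j-\frac1{q^{-j}+1/\chi}\Big|\le\frac{Cj^{-2}q^{-j}}{(q^{-j}+|1/\chi|)^2}.$$
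Only the terms $j\ge N(x)-1$ contribute to (1.1) and (7.2), and $|P_j-P_{j+1}|\le n^{-j}$. The resulting series is bounded by a constant times its first term. Comparison with (1.2) proves (1.4).

### Part (d)

Let $\varepsilon=0$, so that $\gamma=1/j$. Put $r_0=q^{-j}$ and $g_j=g_c[j]$. We know that $\Gamma=r_0^{-1}(1+O(\gamma))$. By Proposition 6, up to factors $1+\tilde O(\gamma)$,
$$b_1=r^{-1},\qquad b_2=g_j\,u\,r^{-2},\qquad b_3=4g_j^2u^2r^{-3}.$$
The quantities $d_i/u^i$ and $\Phi/u$ are unchanged by merges, and $\dot u=2u/r$.

By (7.4) and (7.7), the time derivative of $d_1/u$ is $\tilde O(\gamma^2r_0^{-2}r^{-1})$. With (7.5) this gives
$$d_1/u=2g_jr_0^{-2}+\tilde O(\gamma^2r_0^{-2}).$$
In the same way, up to factors $1+\tilde O(\gamma)$, the quantity $d_2/u^2$ starts at $24g_j^2r_0^{-3}$ and has time derivative $8g_j^2r_0^{-2}r^{-2}$. Hence
$$d_2/u^2=8g_j^2r_0^{-2}\Big(\frac1r+\frac2{r_0}\Big)+\tilde O(\gamma^3r_0^{-2}r^{-1}).$$
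Substituting in (7.8),
$$\frac d{dt}\frac\Phi u=24g_j^2\,u\Big(\frac1r-\frac1{r_0}\Big)+\tilde O(\gamma^3/r).$$

Let $\Upsilon(r)=\int_0^ru\,dr$. Then $\Upsilon(q^{-k})=q^{-k-1}$, and $r^{-2}dr=n^kd\Upsilon$ in stage $k$. Integrating by parts twice gives, up to an error $O(\gamma^3r_0)$,
$$\begin{aligned}\Pi_j=\int_0^{r_0}\Phi\,dr&=24g_j^2\int_0^{r_0}\Upsilon u\Big(\frac1r-\frac1{r_0}\Big)dr=12g_j^2\int_0^{r_0}\frac{\Upsilon^2}{r^2}\,dr\\&=4g_j^2\sum_{k>j}n^k\big(q^{-3k}-q^{-3k-3}\big)=4g_j^2\,\frac{1-q^{-3}}{q-1}\,q^{-j}.\end{aligned}$$
Since $1/g_j=8Bj+O(\log j)$, we obtain
$$\Gamma_j=q^j\big(1-\kappa_Lj^{-2}+O(j^{-3}\log j)\big).$$
Insert this in (7.2). The terms $q^j(P_j-P_{j+1})(x)$ vanish for $j<N-1$, are $O(q^{-j})$, and sum to $|x|^{-2}$. So replacing $j^{-2}$ by $N^{-2}$ costs $O(|x|^{-2}N^{-3})$. This proves (d). ∎

## 8. Proof of Theorem 2

Write $\|f\|=\sum_x(1+|x|/\sqrt{T^*})^p|f(x)|$. Let $\mathcal C$ consist of the two rays $\arg\varepsilon=\pm(\pi+\delta)/2$, $|\varepsilon|\ge1/T$, joined by the arc $|\varepsilon|=1/T$ through the positive axis.

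In (W), $G$ is analytic in $\mathcal D$ and is $O(1/|\varepsilon|)$ at infinity. Laplace inversion gives
$$e^{-\beta_cT}c_T(x)=\frac1{2\pi i}\int_{\mathcal C}e^{\varepsilon T}G(\beta_c+\varepsilon,x)\,d\varepsilon .$$
In (S) the same holds with $\mathcal C$ cut off at $|\operatorname{Im}\varepsilon|=\pi$, by Cauchy's coefficient formula and periodicity. For the free walk, with $\mu_0=\varepsilon T/T^*$,
$$\frac{T^*}T\,\mathbb P(X_{T^*}=x)=\frac1{2\pi i}\int_{\mathcal C}e^{\varepsilon T}G_0(\mu_0,x)\,d\varepsilon .$$

Put $y=T|\varepsilon|$. On $\mathcal C$ we have $|e^{\varepsilon T}|\le Ce^{-cy}$. By Theorem 1 and (1.2), $\|G\|$ and $\|G_0(\mu_0,\cdot)\|$ are bounded on $\mathcal C$ by a power of $T$. So the part $y\ge\sqrt T$ contributes $O(e^{-c\sqrt T})$ in norm.

Now let $1\le y\le\sqrt T$ and $\mu_1=1/\chi(\beta_c+\varepsilon)$. Both $K(\varepsilon)$ and $K(1/T)$ are of order $\log T$, and they differ by $O(1+\log y)$. By (6.2) and $(\log g_c)'=O(1/\ell)$,
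$$\log(\mu_1/\mu_0)=O\Big(\frac{1+\log y}{\log T}\Big).$$

Suppose $|\mu|\asymp y/T^*$ and $|\arg\mu|\le3\pi/4$. By (1.2) and $p<2$, the contributions of the spheres $N(x)=N$ to $\|G_0(\mu,\cdot)\|$ decay geometrically on both sides of $q^N\approx1/|\mu|$. Their total is $O(1/|\mu|)$. This has two consequences:

- By (1.4), $\|G-G_0(\mu_1,\cdot)\|\le C/(|\mu_1|\log^2T)$.
- By Cauchy's estimate, $\|\mu\,\partial_\mu G_0(\mu,\cdot)\|\le C/|\mu|$ when $|\arg\mu|\le2\pi/3$.

Together they give
$$\|G(\beta_c+\varepsilon,\cdot)-G_0(\mu_0,\cdot)\|\le C\,\frac{T^*}y\,\frac{1+\log y}{\log T}.$$
Integrating over $\mathcal C$,
$$\Big\|e^{-\beta_cT}c_T(\cdot)-\frac{T^*}T\,\mathbb P(X_{T^*}=\cdot)\Big\|\le\frac C{\log T}\,\frac{T^*}T.\tag{8.1}$$
Summation over $x$ gives the formula for $c_T$.

The free walk takes steps with law $P_k$ at rate $\bar a_k$. With probability $e^{-tq^{-k}}$ it takes no step of level above $k$ by time $t$. Given that its highest step has level $k$, it is uniform on $\Lambda_k$. Hence $\mathbb E|X_t|^p\asymp t^{p/2}$ for $t\ge1$ and $0<p<2$. In particular $\|\mathbb P(X_{T^*}=\cdot)\|\le C$.

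Dividing (8.1) by $e^{-\beta_cT}c_T$ now proves the second assertion. The remaining ones follow from $T^*\sim AT(\log T)^{1/4}$, which is (1.5). ∎
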